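\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Mordell--Weil Groups in Positive Characteristic]
{On the Mordell--Weil Groups of Elliptic Surfaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

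\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic $p>0$. We determine the groups which occur as $E(k(t))$ for a non-constant elliptic curve $E$. They are exactly the groups
$$\Z^r\oplus T,\qquad r\ge\rho_p(T),$$
where $T$ belongs to the known finite list of torsion groups and $\rho_p(T)$ is the rank of one explicit curve. Each of them also occurs over every function field over $k$. In particular, every non-negative integer is the rank of an elliptic curve over every such field. The proof rests on a quadratic base change which raises the rank by exactly one.
\end{abstract}
\maketitle

\section{Introduction} \label{s1}
\noindent Let $k$ be an algebraically closed field of characteristic $p>0$, and let $E$ be an elliptic curve over $k(t)$ which is not constant, that is, not defined over $k$. By the theorem of Lang and N\'eron,
\begin{equation}\label{e1.1}
E(k(t))\simeq\Z^r\oplus T
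\end{equation}
with $T$ finite. The subject of this paper is the set of pairs $(r,T)$ for which \eqref{e1.1} can hold.

The possibilities for $T$ are known. Let $\cT_p$ be the set of groups $T$ which arise when $E$ is non-isotrivial, meaning that $j(E)\notin k$. Write $(m,n)$ for $\Z/m\Z\oplus\Z/n\Z$. By the work of Cox and Parry \cite{CP} in 1980 and of McDonald \cite{Mc} in 2018 (see also \cite[Theorem 2.1]{AM}), $\cT_p$ consists of those of the nineteen groups
$$(1,1),\ldots,(1,10),\ (1,12),\ (2,2),\ (2,4),\ (2,6),\ (2,8),\ (3,3),\ (3,6),\ (4,4),\ (5,5)$$
for which $p\nmid m$, together with at most three further groups when $p\le11$.

Much less is known about $r$. Oguiso and Shioda \cite{OS} listed the groups which come from rational elliptic surfaces, where $r\le8$. In general the rank is unbounded, as was shown by Tate and Shafarevich \cite{TS} with isotrivial curves, and by Shioda \cite{S2} and Ulmer \cite{U1} with non-isotrivial ones. Many more curves of large rank have come from Berger's construction \cite{Be}, \cite{U4}. For instance, Occhipinti \cite{Oc} found a curve of rank at least $d$ over $k(t^{1/d})$ for every $d$ prime to $p$. There are also exact formulae for special families, such as that of Concei\c c\~ao, Hall and Ulmer \cite{CHU} for the Legendre curve over $k(t^{1/d})$, whose values depend on the arithmetic of $p$ modulo the divisors of $d$. As far as we are aware, it has not been shown for any $p$ that every integer $r\ge0$ occurs in \eqref{e1.1}, even with no condition on $T$.

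Let $k_0$ be the algebraic closure of $\F_p$ in $k$. To each $T\in\cT_p$ we attach a curve $E_T$ over $k_0(t)$. When $|T|\le4$ it is a curve of rank $0$ displayed in Section \ref{s5}. When $|T|\ge5$ it is the universal elliptic curve containing $T$, for which equations may be found in \cite{Mc} and \cite{AM}. Put
$$\rho_p(T)=\rk E_T(k_0(t)).$$
By a function field over $k$ we mean a finitely generated extension of $k$ of positive transcendence degree. Our main result is as follows.

\begin{thm}\label{t1.1}
Let $r\ge0$ and let $T$ be a finite abelian group. There is a non-constant elliptic curve $E$ over $k(t)$ satisfying \eqref{e1.1} if and only if
$$T\in\cT_p\qquad\text{and}\qquad r\ge\rho_p(T).$$
When this is so, over every function field $K$ over $k$ there are infinitely many pairwise non-isogenous, non-isotrivial elliptic curves $E$ with $E(K)\simeq\Z^r\oplus T$. In particular this holds for $\Z^r$, for every $r\ge0$.
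\end{thm}

The threshold $\rho_p(T)$ is small. When $p\nmid|T|$, which is automatic for $p\ge13$, it is bounded as follows.
\begin{equation}\label{e1.2}
\begin{array}{l|c}
T&\rho_p(T)\\ \hline
|T|\le4,\ (1,5),\ (1,6),\ (2,4),\ (3,3)&0\\
(1,7),\ (1,8),\ (2,6),\ (4,4)&\le2\\
(1,9),\ (1,10),\ (3,6)&\le4\\
(1,12),\ (2,8)&\le6\\
(5,5)&\le8
\end{array}
\end{equation}
It does depend on $p$. For $T=(4,4)$, Shioda \cite{S1} showed that it is $0$ when $p\equiv1\pmod4$ and $2$ when $p\equiv3\pmod4$. Thus $\Z^r\oplus(\Z/4\Z)^2$ occurs over $k(t)$ for all $r\ge2$ and all odd $p$, while for $r=0$ or $1$ it occurs precisely when $p\equiv1\pmod4$.

We deduce Theorem \ref{t1.1} from a result on base change. If $E$ is a curve over $k_0(t)$ and $h\in K\setminus k$, let $h^*E$ be the curve over $K$ obtained by substituting $h$ for $t$.

\begin{thm}\label{t1.2}
Let $E$ be an elliptic curve over $k_0(t)$ with at least one place of multiplicative reduction, let $K$ be a function field over $k$, and let $n\ge0$. Then there are elements $h\in K\setminus k$ such that
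$$(h^*E)(K)\simeq E(k_0(t))\oplus\Z^n,$$
and the resulting curves $h^*E$ lie in infinitely many isogeny classes.
\end{thm}

The growth of the rank in a cover is at most the number of new Frobenius eigenvalues which are roots of unity. In a family of covers this number is controlled by the zero weight of the monodromy group, and Section \ref{s2} shows that for the simplest cyclic covers of the line the zero weight occurs at most once in each twist. The group theory is in \ref{s2.1}, and Artin--Schreier and Kummer twists are treated in \ref{s2.2} and \ref{s2.3}. The use of monodromy to bound analytic ranks of twists is due to Katz \cite{K3}; see also Ulmer \cite{U2}. Our Kummer families are middle convolutions in the sense of \cite{K2}, and the quadratic ones were studied over $\mathbb C$ by Doran and Kostiuk \cite{DK}. The main results of \cite{K3} concern twists by functions of large degree, whereas our covers must have genus $0$.

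Section \ref{s3} collects the arithmetic inputs. The deepest is Qiu's theorem \cite{Qi} on curves of analytic rank one, which turns a single new eigenvalue into a new point. That eigenvalue is forced on us by parity. The observation that parity forces extra classes over $k_0$ goes back to Swinnerton-Dyer (see \cite{Ar}), and it was exploited for K3 surfaces by Bogomolov, Hassett and Tschinkel \cite{BHT}. Our use of Chebotarev's theorem to exclude any further classes is close to that of Charles \cite{Ch}.

In Section \ref{s4} we prove Theorem \ref{t1.2}, passing from the line to an arbitrary curve by a degeneration. Theorem \ref{t1.1} is deduced in Section \ref{s5}.

We fix a prime $\ell\ne p$, and all sheaves are constructible $\Ql$-sheaves. The letter $\psi$ denotes a non-trivial character of $\F_p$, and $\chi$ a non-trivial multiplicative character of a finite subfield of $k_0$. The corresponding Artin--Schreier and Kummer sheaves on $\A^1$ are $\cL_\psi$ and $\cL_\chi$, the latter being extended by zero at the origin. For a sheaf $\cG$ on a curve and a point $s$, we write $\cG_s$ for the stalk, $\cG(s)$ for the generic stalk viewed as a representation of the inertia group at $s$, and $\Sw$ for the Swan conductor.

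\section{The Structure of the Monodromy Groups} \label{s2}

\subsection{Some preliminary lemmata}\label{s2.1}

For a representation $W$ of a semisimple Lie algebra over $\Ql$, let $W_\mu$ be the weight space of weight $\mu$.

\begin{lem}\label{lem2.1}
Let $\g\subseteq\mathfrak{gl}(W)$ be a non-zero semisimple Lie algebra acting irreducibly on $W$, and let $d$ be the least rank of a non-zero element of $\g$. Suppose that $d\le2$ and $W_0\ne0$. Then $d=2$, $\dim W_0=1$, and $\g$ is simple of type $A_1$, $B_n$ with $n\ge2$, or $G_2$.
\end{lem}

\begin{proof}
The elements of rank at most $d$ form a closed cone in $\g$, stable under the adjoint group. By Borel's fixed point theorem this cone contains a line stable under a Borel subgroup. Hence it contains the highest root vector $e_\theta$ of a simple ideal $\g'$.

Write $\g=\g'\oplus\g''$ and $W=W'\otimes W''$. Both factors have the weight $0$. If $\g''\ne0$, then $W''$ also has at least two non-zero weights, since its weights sum to zero, and so $d\ge\dim W''\ge3$. Thus $\g$ is simple.

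Let $w_i$ be the number of weights $\mu$ of $W$, counted with multiplicity, with $\langle\mu,\theta^\vee\rangle\ge i$. The representation theory of $\mathfrak{sl}_2$ gives
$$d=w_1+w_2.$$
Some root is a weight of $W$, for otherwise $\g$ would annihilate $W_0$.

Suppose first that $\theta$ is a weight. Then $w_2\ge1$, whence $w_1=w_2=1$ and $d=2$. Every root is now a weight, so $\theta$ is the only root $\alpha$ with $\langle\alpha,\theta^\vee\rangle>0$. As the root system is irreducible, it is of type $A_1$, and $\dim W_0=1$.

Otherwise there are two root lengths, the short roots are weights, and the long roots are not. The number of short roots $\alpha$ with $\langle\alpha,\theta^\vee\rangle>0$ is $2$ for $B_n$ and $G_2$, is $2n-2$ for $C_n$, and is $6$ for $F_4$. Since $C_2=B_2$, the type is $B_n$ or $G_2$. Moreover $d=2$ and the short roots have multiplicity one. Now $0$ is not the highest weight, so $W_0=\sum e_{-\alpha}W_\alpha$, the sum being over the simple roots. Only one of these is short, and therefore $\dim W_0=1$.
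\end{proof}

Let $\cM$ be a sheaf on $\A^1$ over $k_0$ which is defined over a finite field, and which is lisse and semisimple on a dense open set $U$. Let $V$ be its generic stalk, and let $G$ be the Zariski closure of the image of $\pi_1(U)$ in $GL(V)$. By \cite[1.3.9]{De} the identity component $G^0$ is semisimple. We put
$$m_0(\cM)=\dim V_0,$$
the weights being those of the Lie algebra $\g$ of $G$. This number is additive in direct sums, because the group $G^0$ of a sum maps onto that of each summand.

\begin{lem}\label{lem2.2}
Suppose that $V$ is irreducible and that the following conditions hold.
\begin{enumerate}[(a)]
\item At every point of $\A^1$, the inertia invariants have codimension at most $2$ in $V$.
\item $G$ contains a scalar multiple of a unipotent element $u$ with $\rk(u-1)=2$.
\item Either $\cM(\infty)$ is tame, or else $p=2$, $\dim V$ is odd, and all slopes of $\cM(\infty)$ are at most $1$.
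\end{enumerate}
Then $m_0(\cM)\le1$. If in addition $G$ has an element with eigenvalues $\zeta,1,\ldots,1$, where $\zeta\ne\pm1$, then $m_0(\cM)=0$.
\end{lem}

\begin{proof}
Assume that $V_0\ne0$. By the Jordan decomposition $u\in G$, so $\log u$ is an element of $\g$ of rank $2$. Let $V^1,\ldots,V^m$ be the isotypic components of $V$ under $\g$. The group $G$ permutes them transitively. Hence each is non-trivial and has the weight $0$, and so has dimension at least $3$.

If $g\in G$ moves $V^i$ to another component, then $g-1$ is injective on $V^i$ and has rank at least $3$. By (a), the inertia groups at the points of $\A^1$ therefore preserve every component. Thus the set of components defines a connected finite \'etale cover $Y\to\A^1$ of degree $m$.

This cover is tame at $\infty$. That is clear under the first alternative in (c). Under the second, its permutation representation has slopes at most $1$ and contains the trivial representation, so its Swan conductor is at most $m-1$. By the Grothendieck--Ogg--Shafarevich formula, the Euler characteristic of $Y$ is at least $1$. Hence the completion of $Y$ has just one point above $\infty$. The ramification index there is $m$, which divides $\dim V$ and so is odd. Thus the cover is again tame. As $\A^1$ has no non-trivial tame covers, $m=1$.

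We now have $V=W^{\oplus b}$ with $W$ faithful and irreducible for $\g$. By Lemma \ref{lem2.1} the rank of $\log u$ on $W$ is at least $2$, so $b=1$, and the same lemma gives $\dim V_0=1$.

For the last assertion, note that the algebras in Lemma \ref{lem2.1} have no outer automorphisms. By Schur's lemma every element of $G$ is a scalar multiple of an element of $G^0$. Also $-1$ belongs to the Weyl group, so the eigenvalues of an element of $G^0$ are stable under inversion. Hence $c\zeta,c,\ldots,c$ would be stable under inversion for some scalar $c$. Since $\dim V\ge3$, this forces $c^2=1$ and $\zeta^2=1$, a contradiction.
\end{proof}

To verify (a), (b) and (c) we use the Fourier transform. Call a sheaf $\cG$ on $\A^1$ \emph{admissible} if it is the direct image of an irreducible lisse sheaf on a dense open set and is not isomorphic to $\cL_{\psi}(at)$ for any $a\in k_0$. Its Fourier transform $\widehat\cG$ has stalks
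$$\widehat\cG_\lambda=H^1_c(\A^1,\cG\otimes\cL_\psi(\lambda t)).$$
The following facts are due to Laumon \cite{La}; see also \cite[\S\S7.3--7.5]{K1}. All the isomorphisms are over $k_0$.

\begin{lem}[Laumon, 1987]\label{lem2.3}
Let $\cG$ be admissible.
\begin{enumerate}[(i)]
\item The sheaf $\widehat\cG$ is admissible, and its transform is the pull-back of $\cG$ by $t\mapsto-t$. The transform carries additive convolution with compact supports to tensor product, and $\widehat{\cL_\chi}\simeq\cL_{\overline\chi}$.
\item There is a canonical decomposition
$$\widehat\cG(\infty)\simeq R\oplus\bigoplus_{s\in k_0}\cL_\psi(s\lambda)\otimes\Phi\bigl(\cG(s)/\cG_s\bigr).$$
All slopes of $R$ exceed $1$, and $R=0$ if and only if all slopes of $\cG(\infty)$ are at most $1$.
\item Here $\Phi$ is an equivalence from representations of inertia at a finite point to representations of inertia at $\infty$ with slopes less than $1$. We have $\dim\Phi(W)=\dim W+\Sw W$ and $\Sw\Phi(W)=\Sw W$. If $W$ is unipotent, then $\Phi(W)\simeq W$ and $\Phi(W\otimes\cL_\chi)\simeq W\otimes\cL_{\overline\chi}$, where unipotent representations with the same Jordan blocks are identified.
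\end{enumerate}
\end{lem}

\subsection{The case of an Artin--Schreier twist}\label{s2.2}

From now until the end of Section \ref{s4}, $E$ is an elliptic curve over $k_0(t)$ with a place of multiplicative reduction. In particular it is non-isotrivial. Let $S\subset\PP^1$ be its set of bad places, and let $\cF$ be the direct image on $\PP^1$ of the lisse sheaf $T_\ell E\otimes\Ql$ on $\PP^1\setminus S$. By Igusa's theorem \cite{Ig} the monodromy of $\cF$ is Zariski dense in $SL_2$. So its restriction to $\A^1$, which we also call $\cF$, is admissible. The exponent of the conductor at $s$ is
$$n_s=\dim\bigl(\cF(s)/\cF_s\bigr)+\Sw\cF(s).$$

We are free to change the coordinate $t$. In the rest of this section we suppose that \emph{$E$ has good or multiplicative reduction at $\infty$}, so that $\cF(\infty)$ is unipotent, and we put
\begin{equation}\label{e2.1}
N=\sum_{s\in\A^1}n_s.
\end{equation}

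\begin{lem}\label{lem2.4}
The sheaf $\widehat\cF$ is lisse and irreducible of rank $N$ on $\A^1\setminus\{0\}$. The representation $\widehat\cF(0)$ is unipotent, and its invariants have codimension $2$. If $p=2$ and $N$ is odd, then $m_0(\widehat\cF)\le1$.
\end{lem}

\begin{proof}
The irreducibility and the rank come from Lemma \ref{lem2.3} applied to $\cF$. Now apply part (ii) of that lemma to $\cG=\widehat\cF$. The left side is unipotent of dimension $2$. Hence $R=0$, the terms with $s\ne0$ vanish, and $\widehat\cF(0)/\widehat\cF_0$ is unipotent of dimension $2$. This proves the first two assertions, and shows that the slopes of $\widehat\cF(\infty)$ are at most $1$. A topological generator $u$ of the image of inertia at $0$ has $\rk(u-1)=2$, so the last assertion follows from Lemma \ref{lem2.2}.
\end{proof}

\subsection{The case of a Kummer twist}\label{s2.3}

Let $\cM_\chi$ be the convolution of $\cF$ and $\cL_\chi$ with compact supports, so that
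$$(\cM_\chi)_\lambda=H^1_c(\A^1,\cF\otimes\cL_\chi(\lambda-t)).$$
The cohomology in the other degrees vanishes, since $\cF$ is irreducible of rank $2$ and has no sections with finite support.

\begin{lem}\label{lem2.5}
The sheaf $\cM_\chi$ is lisse and irreducible of rank $N$ on $\A^1\setminus S$.
\begin{enumerate}[(i)]
\item We always have $m_0(\cM_\chi)\le1$.
\item If $\infty\notin S$ and the order of $\chi$ exceeds $2$, then $m_0(\cM_\chi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\cM=\cM_\chi$. Its Fourier transform is $\widehat\cF\otimes\cL_{\overline\chi}$. This is admissible, because by Lemma \ref{lem2.4} it has rank greater than $1$ and no inertia invariants at $0$. By inversion $\cM$ is admissible. Lemma \ref{lem2.3} applied to $\widehat\cF\otimes\cL_{\overline\chi}$ gives
$$\cM(\infty)\simeq\widehat\cF(0)\otimes\cL_\chi.$$
Thus $\cM$ has rank $N$ and satisfies (b) and (c) of Lemma \ref{lem2.2}.

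Next we compare the decompositions of $\widehat\cM(\infty)$ and $\widehat\cF(\infty)$. A tame twist does not alter slopes, so for each $s\in k_0$ we obtain
\begin{equation}\label{e2.2}
\Phi\bigl(\cM(s)/\cM_s\bigr)\simeq\Phi\bigl(\cF(s)/\cF_s\bigr)\otimes\cL_{\overline\chi}.
\end{equation}
On subtracting the Swan conductor from the dimension on each side, we find that
$$\dim\bigl(\cM(s)/\cM_s\bigr)=\dim\bigl(\cF(s)/\cF_s\bigr)\le2.$$
Hence $\cM$ is lisse outside $S$ and satisfies (a). This proves (i).

In the situation of (ii), there is a place $s\in\A^1$ of multiplicative reduction. There $\cF(s)/\cF_s$ is the trivial character, and \eqref{e2.2} gives $\cM(s)/\cM_s\simeq\cL_\chi$. So some element of the inertia group has eigenvalues $\zeta,1,\ldots,1$, where $\zeta$ has the same order as $\chi$. The last part of Lemma \ref{lem2.2} now applies.
\end{proof}

\section{The Arithmetic Inputs} \label{s3}

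Our new points come from the following consequence of the Gross--Zagier--Zhang formula over function fields. It is proved in all characteristics by Qiu \cite[\S1.2]{Qi}, following work of Ulmer \cite{U2} for $p>3$.

\begin{lem}[Qiu, 2022]\label{lem3.1}
Let $E'$ be a non-isotrivial elliptic curve over a global function field $F$. If $L(E'/F,s)$ has a simple zero at $s=1$, then $E'(F)$ has rank $1$.
\end{lem}

For an invertible linear map $g$, let $\nu(g)$ be the number of its eigenvalues, counted with multiplicity, which are roots of unity. If $W$ is a cohomology group of objects over $k_0$ which are defined over $\F_q$, we write $\nu(W)$ for $\nu(\Fr_q|W)$. This does not change when $\F_q$ is enlarged.

Let $C$ be a smooth projective connected curve over an algebraically closed field $\Omega\supseteq k_0$, and let $h:C\to\PP^1$ be finite and separable. Let $\cF_h$ be the sheaf on $C$ attached to $h^*E$ as $\cF$ is attached to $E$. It equals $h^*\cF$ when $h$ is \'etale over $S$. We put
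$$H=H^1(\PP^1,\cF),\qquad H(h)=H^1(C,\cF_h),\qquad Q(h)=H(h)/h^*H.$$

\begin{lem}\label{lem3.2}
The map $h^*:H\to H(h)$ is injective, and there is a natural injection
$$\bigl((h^*E)(\Omega(C))/E(\Omega(t))\bigr)\otimes\Ql\longrightarrow Q(h).$$
In particular, when $\Omega=k_0$,
$$\rk(h^*E)(k_0(C))-\rk E(k_0(t))\le\nu(Q(h)).$$
\end{lem}

\begin{proof}
The Mordell--Weil groups are finitely generated, so the Kummer maps
$$E(\Omega(t))\otimes\Ql\to H,\qquad(h^*E)(\Omega(C))\otimes\Ql\to H(h)$$
are injective. They commute with pull-back and with trace, and pull-back followed by trace is multiplication by $\deg h$. Thus $h^*$ is injective, and each quotient is identified with the kernel of the trace. This gives the injection. When $\Omega=k_0$, all the points are defined over one finite field of constants, so a power of Frobenius fixes their images.
\end{proof}

The spaces of Section \ref{s2} arise in this way. Suppose that $E$ has good or multiplicative reduction at $\infty$. If $p\nmid e$ and $\lambda\in k_0\setminus S$, then on decomposing under the Galois group of the cover we have
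\begin{equation}\label{e3.1}
Q(h)=\bigoplus_{\chi^e=1,\ \chi\ne1}(\cM_\chi)_\lambda\qquad\text{for }h(z)=\lambda-z^e.
\end{equation}
Likewise, if $p=2$ and $\lambda\ne0$, then
\begin{equation}\label{e3.2}
Q(h)=\widehat\cF_\lambda\qquad\text{for }h(z)=(z^2+z)/\lambda.
\end{equation}
Here we have used the fact that the non-trivial twists of $\cF$ have no inertia invariants at the branch points, so that their direct images there agree with their extensions by zero. Both identities respect Frobenius.

The next lemma converts information about monodromy into information about Frobenius.

\begin{lem}\label{lem3.3}
Let $\cM$ be a lisse sheaf on a smooth connected curve $U$ over $k_0$, both being defined over a finite field, and let $d\ge0$. Suppose that either
\begin{enumerate}[(i)]
\item $\nu(\cM_\lambda)\le d$ for one point $\lambda\in U(k_0)$, or
\item $U\subseteq\A^1$, $\cM$ is semisimple and $m_0(\cM)\le d$.
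\end{enumerate}
Then $\nu(\cM_\lambda)\le d$ for infinitely many $\lambda\in U(k_0)$.
\end{lem}

\begin{proof}
The image $\Gamma$ of the arithmetic fundamental group lies in $GL_n(\Lambda)$ for some finite extension $\Lambda$ of $\Q_\ell$. Only finitely many roots of unity have degree at most $n$ over $\Lambda$; let $w$ be a common multiple of their orders. For $g\in\Gamma$, the condition $\nu(g)\le d$ is equivalent to
\begin{equation}\label{e3.3}
(X-1)^{d+1}\nmid\det(X-g^w).
\end{equation}
This is a Zariski open condition, invariant under conjugation. By Chebotarev's density theorem it suffices to show that one element of $\Gamma$ satisfies it.

In case (i) a Frobenius element does so. In case (ii), take an element of a maximal torus of $G^0$ at which no non-zero weight of $V$ takes a $w$-th root of unity as its value. It satisfies \eqref{e3.3}. Hence \eqref{e3.3} defines a non-empty open subset of $G$, and this meets the image of the geometric fundamental group, which is Zariski dense in $G$.
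\end{proof}

We shall also use two standard facts. First, the Mordell--Weil group of a non-isotrivial elliptic curve over the function field of a curve is unchanged when the algebraically closed field of constants is enlarged. This follows from the Shioda--Tate description of that group as a quotient of the N\'eron--Severi group. Secondly, its torsion subgroup is annihilated by a positive integer $M(p,g)$ which depends only on $p$ and the genus $g$ of the curve. This is because the genera of the modular and Igusa curves tend to infinity; see \cite{Le} or \cite[Lecture 1, Proposition 7.1]{U3}.

\section{Proof of Theorem \ref{t1.2}} \label{s4}
\noindent We begin by adding one point while keeping the base rational.

\begin{lem}\label{lem4.1}
There is a separable $h\in k_0(z)$ of degree $2$ such that
$$(h^*E)(k_0(z))\simeq E(k_0(t))\oplus\Z.$$
\end{lem}

\begin{proof}
If $\sum_{s\in\PP^1}n_s$ is odd, move a good place to $\infty$. If it is even, move a multiplicative place to $\infty$, so that $n_\infty=1$. In either case the number $N$ in \eqref{e2.1} is odd.

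Let $h_\lambda(z)=\lambda-z^2$ when $p$ is odd, and $h_\lambda(z)=(z^2+z)/\lambda$ when $p=2$. By \eqref{e3.1}, \eqref{e3.2} and Lemmata \ref{lem2.4}, \ref{lem2.5}(i) and \ref{lem3.3}, there are infinitely many $\lambda\in k_0$ for which
$$\dim Q(h_\lambda)=N,\qquad\nu(Q(h_\lambda))\le1.$$
Different values of $\lambda$ give different quadratic extensions of $k_0(t)$. If the torsion grows in one of them, then that extension is generated by one of the finitely many points of $E$ annihilated by $M(p,0)$. So we may fix $h=h_\lambda$ as above for which the torsion does not grow.

Let $E'$ be the quadratic twist of $E$ by this extension. Then $Q(h)$ is the space $H$ formed with $E'$ in place of $E$. The Weil pairing and Poincar\'e duality give it a non-degenerate bilinear form preserved by Frobenius. Hence the eigenvalues which are not roots of unity fall into pairs $\alpha,\alpha^{-1}$. Since $N$ is odd, we have $\nu(Q(h))=1$.

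Choose a field of definition $\F_q$ so large that the one eigenvalue which is a root of unity equals $1$. Then
$$L(E'/\F_q(t),s)=\det\bigl(1-q^{1-s}\Fr_q\,|\,Q(h)\bigr)$$
has a simple zero at $s=1$. By Lemma \ref{lem3.1}, $E'$ has a point of infinite order, so the rank of $E$ grows by at least one in the extension. By Lemma \ref{lem3.2} it grows by at most one.
\end{proof}

Next we change the base curve without adding any points. The idea is to let a cover by $C$ degenerate to a Kummer cover of the line.

\begin{lem}\label{lem4.2}
Let $C$ be a smooth projective connected curve over $k_0$, let $P\in C(k_0)$, and let $e\ne p$ be an odd prime. Suppose that $\phi\in k_0(C)$ has polar divisor $eP$. Then there is a $\gamma\in PGL_2(k_0)$ such that $h=\gamma\circ\phi$ is \'etale over $S$ and $\nu(Q(h))=0$.
\end{lem}

\begin{proof}
Let $J$ be the Jacobian of $C$. There are infinitely many isogeny classes of elliptic curves over $k_0$, and the good fibres of $E$ take all but finitely many $j$-invariants. So there is a good place $a$ whose fibre $E_a$ satisfies $\Hom(J,E_a)=0$. By Tate's theorem \cite{Ta}, applied over every finite field of definition,
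\begin{equation}\label{e4.1}
\nu\bigl(H^1(C,\Ql)\otimes\cF_a\bigr)=0.
\end{equation}

Move $a$ to $\infty$. We apply Lemmata \ref{lem2.5}(ii) and \ref{lem3.3} to the sum of the $\cM_\chi$ with $\chi$ of order $e$. By \eqref{e3.1} we obtain a $\lambda\in k_0\setminus S$ such that $\nu(Q(\lambda-z^e))=0$. Now take $1/(\lambda-t)$ and $1/z$ as the new coordinates. Then $a=0$, neither $0$ nor $\infty$ lies in $S$, and the map $h_0(z)=z^e$ satisfies
\begin{equation}\label{e4.2}
\nu(H(h_0))=\nu(H).
\end{equation}

Let $X$ be the blow-up of $C\times\A^1$ at $(P,0)$. Let $\epsilon$ be the coordinate on $\A^1$ and $\pi:X\to\A^1$ the projection. The fibre $X_0$ consists of a copy of $C$ and the exceptional line $D$, meeting transversally at one point $x$. Choose a local parameter $w$ at $P$ such that $w^e\phi$ takes the value $1$ at $P$. Then $z=\epsilon/w$ is a coordinate on $D$ which vanishes at $x$, and
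$$f=\epsilon^e\phi=z^e\cdot w^e\phi$$
defines a morphism $X\to\PP^1$. It restricts to $h_0$ on $D$, and to the constant $0$ on the other component of $X_0$. Put $\cG=f^*\cF$.

On the component $C$ of $X_0$, the sheaf $\cG$ is constant with value $\cF_0$, so its sections there map onto $\cG_x$. The Mayer--Vietoris sequence therefore gives
\begin{equation}\label{e4.3}
H^1(X_0,\cG)=\bigl(H^1(C,\Ql)\otimes\cF_0\bigr)\oplus H(h_0),\qquad\dim H^2(X_0,\cG)=2.
\end{equation}
For the second equality, note that the pull-back of $\cF$ by a non-constant map has no $H^2$, because its monodromy is still dense in $SL_2$.

We claim that $R^1\pi_*\cG$ is lisse at $\epsilon=0$. At a point of $X_0$ which is mapped into $S$ we have $z\ne0,\infty$. There $(f,\pi):X\to\PP^1\times\A^1$ is \'etale, so $\cG$ is locally acyclic for $\pi$. At every other point of $X_0$ except $x$, the map $\pi$ is smooth and $\cG$ is lisse, and the same conclusion holds. At $x$ the sheaf $\cG$ is lisse of rank $2$ and $\pi$ is given by $\epsilon=zw$. By \cite[Expos\'e XV]{SGA}, the vanishing cycles at $x$ form a space $Z$ of dimension $2$, placed in degree $1$. Writing $X_{\overline\eta}$ for the geometric generic fibre, we thus have an exact sequence
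$$0\to H^1(X_0,\cG)\to H^1(X_{\overline\eta},\cG)\to Z\to H^2(X_0,\cG)\to H^2(X_{\overline\eta},\cG)=0.$$
By \eqref{e4.3} the surjection $Z\to H^2(X_0,\cG)$ is a bijection. So the specialization map on $H^1$ is an isomorphism, which proves the claim.

By \eqref{e4.1}, \eqref{e4.2} and \eqref{e4.3}, the stalk of $R^1\pi_*\cG$ at $0$ has $\nu=\nu(H)$. By Lemma \ref{lem3.3}(i), the stalk at $\epsilon$ has $\nu\le\nu(H)$ for infinitely many $\epsilon\in k_0^*$. The map $\phi$ is separable and $0,\infty\notin S$, so $h=\epsilon^e\phi$ is \'etale over $S$ for all but finitely many of these $\epsilon$. For such an $\epsilon$ the stalk is $H(h)$, and $\nu(Q(h))=\nu(H(h))-\nu(H)=0$.
\end{proof}

A specialization argument extends this to all function fields.

\begin{lem}\label{lem4.3}
Theorem \ref{t1.2} holds when $n=0$.
\end{lem}

\begin{proof}
We may write $K=k'(C)$, where $k'\supseteq k$ and $C$ is a smooth projective geometrically connected curve over $k'$ with a rational point $P$. This is clear when the transcendence degree $d$ of $K$ is $1$. When $d\ge2$, take a normal projective model of $K$ and project it to $\PP^{d-1}$ from a general linear space of codimension $d$. This space meets the model transversally in finitely many smooth points, which we blow up. By Bertini's theorem the general fibre is a smooth connected curve, and each exceptional divisor is a section.

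Let $g$ be the genus of $C$, and let $e$ be any prime greater than $p$, $2g$ and $M(p,g)^2$. By the Riemann--Roch theorem there is a $\phi\in K$ with polar divisor $eP$. The triple $(C,P,\phi)$ spreads out over a smooth variety $B$ over $k_0$ whose function field lies in $k'$. After shrinking $B$, we have a smooth projective family $\pi:X\to B$ of connected curves on each of which $\phi$ has a single pole, of order $e$.

Choose $b\in B(k_0)$, apply Lemma \ref{lem4.2} to the fibre $X_b$, and put $h=\gamma\circ\phi$ on the whole of $X$. As $\pi$ is proper, we may shrink $B$ around $b$ so that $(h,\pi)$ is \'etale over $S\times B$. Then $h^*\cF$ is locally acyclic for $\pi$, and $R^1\pi_*h^*\cF$ is lisse. Let $\mathcal Q$ be its quotient by the constant sheaf $H$. By construction $\nu(\mathcal Q_b)=0$.

Let $\overline{k'}$ be an algebraic closure of $k'$, and let $\Omega$ be the algebraic closure of $k_0(B)$ in it. Let $B_0$ be a model of $B$ over a finite field over which all our data are defined. The group $(h^*E)(\Omega(C))$ is finitely generated, so its points are defined over a finite extension of the function field of $B_0$. Hence the image of the injection in Lemma \ref{lem3.2} is fixed by an open subgroup of $\pi_1(B_0)$. It is therefore fixed by a power of a Frobenius element at $b$, and so it is zero. Thus $(h^*E)(\Omega(C))$ and $E(\Omega(t))$ have the same rank.

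They also have the same torsion. Indeed, the degree over $\Omega(t)$ of a torsion point of the former is at most $M(p,g)^2$ and divides the prime $e$, so it is $1$. Since
$$E(\Omega(t))=E(k_0(t))\subseteq(h^*E)(K)\subseteq(h^*E)(\overline{k'}(C))=(h^*E)(\Omega(C)),$$
we conclude that $(h^*E)(K)\simeq E(k_0(t))$. Finally, the conductor of $h^*E$ over $\overline{k'}(C)$ has degree $e\sum_{s\in\PP^1}n_s$. So different primes $e$ give non-isogenous curves.
\end{proof}

Multiplicative reduction is preserved by base change. We may therefore apply Lemma \ref{lem4.1} $n$ times in succession, and then apply Lemma \ref{lem4.3} to the resulting curve. This proves Theorem \ref{t1.2}.

\section{Proof of Theorem \ref{t1.1}} \label{s5}
\noindent It remains to describe the curves $E_T$ and to check that Theorem \ref{t1.2} applies to them. For $|T|\le4$ we use the following curves, the last only when $p$ is odd.
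\[
\begin{array}{c|l|l}
T&E_T&\text{fibres at }0,\ \infty\\ \hline
(1,1)&y^2+xy=x^3+t&\mathrm{I}_1,\ \mathrm{II}^*\\
(1,2)&y^2+xy=x^3+tx&\mathrm{I}_2,\ \mathrm{III}^*\\
(1,3)&y^2+xy+ty=x^3&\mathrm{I}_3,\ \mathrm{IV}^*\\
(1,4)&y^2+xy+ty=x^3+tx^2&\mathrm{I}_4,\ \mathrm{I}_1^*\\
(2,2)&y^2=x(x-1)(x-t)&\mathrm{I}_2,\ \mathrm{I}_2^*
\end{array}
\]
Tate's algorithm gives these fibre types in every characteristic. The only other reducible fibre is one of type $\mathrm{I}_2$ at $t=1$ in the last row. The surfaces are rational, and the root lattices of their fibres are $E_8$, $A_1\oplus E_7$, $A_2\oplus E_6$, $A_3\oplus D_5$ and $A_1^2\oplus D_6$. Each has rank $8$ and discriminant $|T|^2$, so the Mordell--Weil group is finite of order $|T|$ (see \cite{OS}). The point $(0,0)$ has order $4$ in the fourth row, and all the $2$-torsion is rational in the fifth. Hence $E_T(k_0(t))\simeq T$, $\rho_p(T)=0$, and $E_T$ has multiplicative reduction at $0$.

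Now let $T=(m,n)\in\cT_p$, with $m\mid n$, $p\nmid m$ and $|T|\ge5$. An automorphism $\alpha\ne1$ of an elliptic curve fixes at most $\deg(\alpha-1)\le4$ points. Consequently ordinary elliptic curves with an embedding of $T$ have a fine moduli space, which is a curve over $k_0$. By Igusa's theorems its irreducible components are distinguished by the Weil pairing on the $m$-torsion, and so they are permuted transitively by $\Aut(T)$. For these facts see \cite[Chapters 4, 10 and 12]{KM}. Let $X_T$ be the smooth complete model of one component, and let $E_T$ be the universal curve over its function field.

\begin{lem}\label{lem5.1}
Let $T\in\cT_p$ and $|T|\ge5$.
\begin{enumerate}[(i)]
\item The curve $X_T$ is rational and $E_T(k_0(X_T))$ has torsion subgroup $T$. Every non-isotrivial curve over $k(t)$ with torsion subgroup $T$ has rank at least $\rho_p(T)$.
\item The curve $E_T$ has multiplicative reduction at every pole of its $j$-invariant.
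\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be any non-isotrivial curve over $k(t)$ with torsion subgroup $T$; there is one by the definition of $\cT_p$. After we adjust the embedding by an automorphism of $T$, the curve $E$ is the pull-back of $E_T$ by a non-constant map $\PP^1\to X_T$ over $k$. By L\"uroth's theorem $X_T$ is rational. Moreover
$$T\subseteq E_T(k_0(X_T))\subseteq E(k(t)),$$
and (i) follows.

Let $F$ be the completion of $k_0(X_T)$ at a pole of $j$, and suppose that the reduction there is additive. Then $E_T$ is the twist of a Tate curve, with parameter $q$ say, by a separable quadratic extension $L/F$. Therefore
$$E_T(F)\simeq\{y\in L^*:\ N_{L/F}(y)\in q^{\Z}\}/q^{\Z}.$$
The elements of norm $1$ form a subgroup of index at most $2$. A torsion element of that subgroup is a root of unity $y$. It lies in $k_0$, so $y^2=N_{L/F}(y)=1$. Thus $E_T(F)$ has at most four torsion points, contrary to $|T|\ge5$.
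\end{proof}

We can now prove Theorem \ref{t1.1}. Suppose that \eqref{e1.1} holds. If $E$ is non-isotrivial, then $T\in\cT_p$. In this case $r\ge\rho_p(T)$, trivially when $|T|\le4$ and by Lemma \ref{lem5.1} otherwise. If $E$ is isotrivial but not constant, then it is the twist of a curve $E_0$ over $k$ by a non-trivial homomorphism from the Galois group of $k(t)$ to $\Aut(E_0)$. Its torsion points are then points of $E_0(k)$ fixed by some $\alpha\ne1$. So $|T|\le4$, and $T\ne(2,2)$ if $p=2$. By the table above, $T\in\cT_p$ and $\rho_p(T)=0$.

Conversely, let $T\in\cT_p$ and $r\ge\rho_p(T)$. We have seen that $E_T$ has a place of multiplicative reduction and that $E_T(k_0(t))\simeq\Z^{\rho_p(T)}\oplus T$. Theorem \ref{t1.2} with $n=r-\rho_p(T)$ supplies the required curves over any function field $K$, and in particular over $k(t)$. This completes the proof.

To obtain \eqref{e1.2}, suppose that $p\nmid|T|$ and $|T|\ge5$. At an additive place the torsion of order prime to $p$ embeds in a component group of order at most $4$. So $E_T$ is semistable, and its bad places are the $c$ cusps of $X_T$. Hence $\rho_p(T)\le\dim H=c-4$. For the groups in the five rows of \eqref{e1.2}, the classical values of $c$ are $4$, $6$, $8$, $10$ and $12$ respectively.

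We close with two remarks. The proof of necessity applies over $k(C)$ whenever the curve $C$ dominates no modular curve $X_T$ of positive genus, so for such $C$ the list of groups is the same as for the line. Also, the curves constructed over $k_0(t)$ are defined over finite fields, as are their points. Hence every group in Theorem \ref{t1.1} is a Mordell--Weil group over $\F_q(t)$ for some power $q$ of $p$, although the argument does not allow $q$ to be fixed in advance.

\end{document}
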